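\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bz}{\mathbf{z}}

\title{KPZ at strong coupling has no upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the lattice KPZ equation in $d$ spatial dimensions, driven by white noise or by noise that is rougher than white by an arbitrary exponent. For every $d$ and all large values of the coupling constant, including the infinite one, we prove that the height at time $T$ fluctuates by at least $T^{c/d^3}$, where $c>0$ is an absolute constant. The growth exponent at strong coupling is therefore positive in every dimension. Equivalently, the bound holds for Gaussian directed polymers at low temperature and for Gaussian last passage percolation.
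\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the KPZ equation \cite{KPZ} in $d$ spatial dimensions,
\begin{equation}\label{eq:KPZ}
(\partial_t-\Delta)h=\lambda|\nabla h|^2+D^\gamma\xi ,
\end{equation}
where $\xi$ is a space-time white noise, $D=(-\Delta)^{1/2}$, $\gamma\ge0$ and $\lambda>0$. Formally, $r^{d/2+\gamma-1}h(r^2t,rx)$ solves the same equation with coupling constant $\lambda r^{1-d/2-\gamma}$, so \eqref{eq:KPZ} is supercritical for $\gamma>1-d/2$. The first nonlinear Picard iterate has infinite variance already for $\gamma\ge(2-d)/4$.

Past the latter threshold, much is known when the coupling is weak. For $d=1$ and $\gamma>1/4$, Gerencs\'er and Toninelli \cite{GT} mollify the noise at scale $\eps$ and take $\lambda=\eps^{2\gamma-1/2}$. They prove that the limit solves a linear equation, in which the only trace of the nonlinearity is an additional white noise. Hairer \cite{Hairer} finds the same new noise when the forcing is attenuated instead. For white noise in $d\ge2$, weak coupling again leads to a linear equation with a stronger noise \cite{CSZ,MU,DGRZ,LZ}.

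We ask what happens when the coupling is strong. The height at time $T$, in units of the cutoff, is then expected to fluctuate by $T^{\beta(d)}$, and $\beta(1)=1/3$ is a theorem for white noise \cite{BQS}. On a tree, which stands for $d=\infty$, the fluctuations stay bounded however strong the coupling is \cite{DS}. It has long been debated whether $\beta(d)$ already vanishes above some finite \emph{upper critical dimension}. Field theoretic arguments and mode coupling theory place such a dimension at or below $4$ \cite{LK,CM}. Simulations and real space renormalisation point the other way \cite{MPP,CGMMP}. See \cite{MMCR} for a recent discussion.

The usual rigorous lower bounds come from perturbing the noise in the whole region that the associated polymer may visit \cite{WA,NP,Piza,Chatterjee,BC}. They lead to inequalities of the type $2\beta\ge1-d\nu$, where $\nu$ is the wandering exponent, and these carry no information in high dimension. For first passage percolation in any dimension, the \emph{largest} deviation from the limit shape, over all directions, is at least logarithmic \cite{Zhang,Nakajima}. This is compatible with bounded fluctuations at each point. We know of no earlier proof, for any $d\ge3$, that the variance of the height even diverges.

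We regularise \eqref{eq:KPZ} by the lattice scheme that preserves the Cole--Hopf transform. Let $p$ be a probability measure on $\{-1,0,1\}^d$ with at least two atoms. For $t=1,2,\dots$ and $x\in\Z^d$ let
\begin{equation}\label{eq:lattice}
h(t,x)=\frac1\lambda\log\sum_{y}p(y)\,e^{\lambda h(t-1,x+y)}+\eta(t,x),\qquad h(0,\cdot)=h_0 .
\end{equation}
If $p$ is the step law of a lazy simple random walk, a Taylor expansion turns the deterministic part of the increment into $p(e_1)(\Delta h+\lambda|\nabla h|^2)$. For $\lambda=\infty$, the first term in \eqref{eq:lattice} is the maximum of $h(t-1,x+y)$ over the support of $p$. Thus $h$ is the free energy of a directed polymer at inverse temperature $\lambda$, and for $\lambda=\infty$ it is a last passage time.

The noise $\eta$ is a centred Gaussian field with
\[
\E\,\eta(t,x)\eta(s,y)=\one_{t=s}R(x-y),\qquad R(x)=\int e^{ik\cdot x}S(k)\,dk .
\]
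Here $dk$ is the normalised Lebesgue measure on the torus dual to $\Z^d$, and $S$ is even, integrable and almost everywhere positive. This covers i.i.d.\ noise, and also $\eta=D^\gamma\xi$ for every $\gamma\ge0$, with $\xi$ i.i.d.\ and $D$ built from the lattice Laplacian.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $d\ge1$ and every $S$ as above there are $\lambda_0,T_0<\infty$ such that
\[
\P\big(|h(T,x)-C_T|\ge T^{c/d^3}\big)\ge \frac cd
\]
for all $\lambda\in[\lambda_0,\infty]$, $T\ge T_0$, $x\in\Z^d$, $C_T\in\R$ and all deterministic $h_0:\Z^d\to\R$. In particular,
\[
\liminf_{T\to\infty}\frac{\log\operatorname{Var}h(T,x)}{2\log T}\ge\frac{c}{d^3}.
\]
\end{theorem}

\begin{remark}
In the supercritical regime $\gamma>1-d/2$, discretising \eqref{eq:KPZ} at fixed coupling on a mesh of size $\eps$ gives \eqref{eq:lattice} with $\lambda\asymp\eps^{1-d/2-\gamma}\to\infty$ and $T\asymp\eps^{-2}$. The solution of the linear equation then has bounded variance in lattice units. So without the damping factor of \cite{GT}, the pointwise fluctuations exceed those of the linear equation by a power of $\eps^{-1}$, for every choice of counterterm and in every dimension.
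\end{remark}

\begin{remark}
The bound is uniform in $h_0$. Sending $h_0$ to $-\infty$ away from one site, it therefore also holds for point-to-point free energies and passage times. For i.i.d.\ noise, heights at distance greater than $2T$ are independent, so their difference obeys the same bound and the surface is algebraically rough.
\end{remark}

We deduce Theorem \ref{thm:main} from a statement about the stability of the polymer, which needs some notation. Fix $\lambda<\infty$, $T$ and $h_0$, and take $x=0$. A \emph{path} is a sequence $\pi=(\pi_1,\dots,\pi_{T+1})$ with $\pi_1=0$ and increments in the support of $p$. A \emph{site} is a pair $z=(t,x)$, $1\le t\le T$, that is visited by some path. For a function $f$ on the finite set of sites, put $f(\pi)=\sum_{t\le T}f(t,\pi_t)$. With $\omega(t,x)=\lambda\eta(T+1-t,x)$, iterating \eqref{eq:lattice} gives
\[
\lambda h(T,0)=\log Z,\qquad Z=\sum_\pi e^{\omega(\pi)+\lambda h_0(\pi_{T+1})}\prod_{t\le T}p(\pi_{t+1}-\pi_t).
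\]
Let $\mu=\mu^\omega$ be the probability measure on paths given by the terms of this sum, and let $\rho(z)$ be the $\mu$-probability of visiting $z$. For sites with $t\ge2$ set
\[
\ell(z)=\ell(z;\omega)=\log\frac{\rho(z)}{1-\rho(z)},\qquad \ell_t=\max_x\ell(t,x).
\]
We call $z$ a \emph{pin} if $\ell(z)>3$. A pin has $\rho(z)>0.95$, so there is at most one at each time.

For $L\ge1$ introduce the norms
\[
|f|_1=\sum_t\max_x|f(t,x)|,\qquad |f|_2^2=\sum_t\max_x|f(t,x)|^2,\qquad \|f\|_L=|f|_1\vee\sqrt L\,|f|_2 .
\]
For a threshold $u\ge3$, the \emph{stability radius} of $z$ at scale $L$ is
\[
m^u_L(z)=\min\{\|f\|_L:\ \ell(z;\omega+f)\le u\},\qquad m_L^u(t)=\max_x m^u_L(t,x).
\]
It measures how much the noise must be changed to move the polymer off $z$, when changes concentrated on fewer than $L$ times are penalised. It vanishes unless $z$ is a pin. It is nondecreasing in $L$, nonincreasing in $u$, and $1$-Lipschitz in $\omega$ for $\|\cdot\|_L$.

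\begin{theorem}\label{thm:main2}
For $\theta\in(0,1/10]$ set $M=\lambda T^\theta$ and $\bar m=T^{-1}\sum_{t=2}^T\E[m^3_T(t)\wedge M]$.
\begin{enumerate}
\item[(a)] If $T$ is large enough, depending only on $d$ and $S$, then for every $x_0\in\R$,
\[
\P\big(|\log Z-x_0|\ge\bar m/4\big)\ge\frac{\bar m}{2M}.
\]
\item[(b)] There is an absolute constant $c\in(0,1/10]$ such that, for $\theta=c/d^3$, one has $\bar m\ge cM/d$ whenever $\lambda\wedge T$ is large enough, depending only on $d$ and $S$.
\end{enumerate}
\end{theorem}

Together, (a) and (b) give $\P(|h(T,0)-C_T|\ge cT^{\theta}/(4d))\ge c/(2d)$. This is Theorem \ref{thm:main} for finite $\lambda$, with $c/2$ in place of $c$. For fixed $T$ the solution converges pointwise as $\lambda\to\infty$, so the case $\lambda=\infty$ follows too.

\section{Proof of Theorem \ref{thm:main2}}

Below, $C$ denotes an absolute constant and $C_S$ a constant depending on $d$ and $S$. Time intervals consist of integers, and we write $z\in I$ when the time of the site $z$ lies in $I$. Since $S>0$ almost everywhere, the finite vector $\omega$ has a density. Hence a locally Lipschitz function of $\omega$ is almost surely differentiable, and its gradient vanishes almost surely on any given level set.

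\subsection{Proof of (a)}

We deform the noise along the pins, at a speed that decreases to zero where the polymer is about to move. Deformations that slow down near a constraint in this way were used for hard-core models by Richthammer \cite{Richthammer} and by Mi\l o\'s and Peled \cite{MP}.

Choose $s_0>0$ such that $E=\{S>s_0\}$ has measure $|E|\ge10/11$, and let $\psi$ have Fourier transform $\one_E/|E|$. Then
\[
\psi(0)=1,\qquad |\psi(x)|\le 1/10\quad\text{for }x\neq0 .
\]
For i.i.d.\ noise, $\psi$ is the indicator of the origin. For $z=(t,x)$ put $\psi_z(s,y)=\one_{s=t}\psi(y-x)$, and let $\partial_z$ be the derivative in $\omega$ in the direction $\psi_z$.

Let $\zeta$ be the field obtained by applying the bounded Fourier multiplier $\one_E/(|E|S)$ to $\omega/\lambda$ on each time slice $\{t\}\times\Z^d$. It is Gaussian and independent in time, its variance $\kappa^2$ depends only on $S$, and $\E\,\zeta(z)\omega(z')=\lambda\psi_z(z')$. For a family $a=(a(z))$ of bounded Lipschitz functions of $\omega$, set
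\[
\partial_a=\sum_za(z)\partial_z,\qquad \delta a=\sum_z\big(\lambda^{-1}a(z)\zeta(z)-\partial_za(z)\big).
\]
Gaussian integration by parts and the isometry for the divergence \cite[Prop.~1.3.1]{Nualart} read
\begin{align}
\E\,\partial_aF&=\E[F\,\delta a],\label{eq:ibp}\\
\E(\delta a)^2&=\sum_{z,z'}\Big(\lambda^{-2}\,\E[\zeta(z)\zeta(z')]\,\E[a(z)a(z')]+\E[\partial_{z}a(z')\,\partial_{z'}a(z)]\Big).\label{eq:iso}
\end{align}
By a cutoff argument, \eqref{eq:ibp} holds for every bounded, locally Lipschitz $F$ such that $\partial_aF$ is integrable.

\begin{lemma}\label{lem:cost}
Let $I$ be an interval with $|I|\le L$. For $z\in I$ let $b(z)\in[0,M]$ be $\Lambda$-Lipschitz in $\omega$ for $\|\cdot\|_L$, and suppose that $b(z)=0$ unless $z$ is a pin. Then $a=L^{-1}b\one_I$ satisfies
\[
\E(\delta a)^2\le\kappa^2T^{2\theta}/L+\Lambda^2 .
\]
\end{lemma}

\begin{proof}
There is at most one pin at each time, so the first part of \eqref{eq:iso} is at most $\kappa^2M^2/(\lambda^2L)$.

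Let $\mathcal P$ be the set of pins in $I$. Almost surely the gradient of $b(z)$ vanishes for all $z\notin\mathcal P$. The sum in the second part of \eqref{eq:iso} is therefore at most $L^{-2}\sum_{z,z'\in\mathcal P}(\partial_{z'}b(z))^2$. For any real numbers $c_{z'}$,
\[
\Big\|\sum_{z'\in\mathcal P}c_{z'}\psi_{z'}\Big\|_L^2\le L\sum_{z'\in\mathcal P}c_{z'}^2 .
\]
The Lipschitz bound thus gives $\sum_{z'\in\mathcal P}(\partial_{z'}b(z))^2\le\Lambda^2L$ for each $z$. Finally, $|\mathcal P|\le L$.
\end{proof}

Apply the lemma with $I=[2,T]$, $L=T$ and $b=m_T^3\wedge M$. For large $T$ it gives $\E(\delta a)^2\le2$. At a pin, $\partial_z\log Z=\mu(\psi_z(\pi))\in[0.9,1]$. Hence $Y=\partial_a\log Z$ satisfies $0\le Y\le M$ and $\E Y\ge0.9\,\bar m$. Let $F$ be $\log Z-x_0$ truncated to $[-\bar m/4,\bar m/4]$. By \eqref{eq:ibp},
\[
\E\big[Y\one_{|\log Z-x_0|<\bar m/4}\big]=\E[F\,\delta a]\le\sqrt2\,\bar m/4\le 0.4\,\bar m .
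\]
Therefore $M\,\P(|\log Z-x_0|\ge\bar m/4)\ge\bar m/2$, which proves (a).\qed

\subsection{Pins, gaps, and the plan for (b)}

For an interval $J\subset[2,T]$ define the \emph{gap}
\[
g_J=-\log\mu^{\otimes2}\big(\pi_t\ne\pi'_t\text{ for all }t\in J\big)\in(0,\infty).
\]
It is the free energy needed to keep two polymers apart during $J$, and it is nondecreasing in $J$. Adding $f$ to $\omega$ multiplies each term of $Z$ by a factor between $e^{-|f|_1}$ and $e^{|f|_1}$. So $\mu^{\omega+f}\le e^{2|f|_1}\mu^\omega$, and $\ell(z)$ and $g_J$ are Lipschitz for $|\cdot|_1$, with constants $2$ and $4$. For $u\in[3,4]$ we have
\begin{equation}\label{eq:floor}
m_L^u(t)\ge(\ell_t-4)/2,\qquad g_{\{t\}}\ge\ell_t-\log2 .
\end{equation}
The first bound follows from the Lipschitz property of $\ell$, and the second from a union bound.

Two paths that stay apart during $J$ cannot both visit a site $z\in J$. Differentiating the definition of $g_J$ gives $\partial_zg_J\ge2\mu(\psi_z(\pi))-1.1$, and so
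\begin{equation}\label{eq:response}
\partial_zg_J\ge1/2\qquad\text{if }z\in J\text{ and }\rho(z)\ge0.85 .
\end{equation}

Under $\mu$ the path is a Markov chain. If $z'$ is not earlier than $z$, the transition probability $\mu(z'|z)$ depends only on the noise after the time of $z$. Moreover,
\begin{equation}\label{eq:markov}
\rho(z')\ge\rho(z)\mu(z'|z),\qquad\text{and}\qquad\mu(z'|z)\ge0.9\ \text{ if $z$ and $z'$ are pins.}
\end{equation}

The next lemma is the reason for taking $\lambda$ large. Its first step is the standard overlap identity, see for instance \cite{CH,CC}.

\begin{lemma}\label{lem:pins}
For $\alpha\ge1$ one has $\sum_{t=2}^T\P(\ell_t\le\alpha)\le C_S\,\alpha T/\lambda$.
\end{lemma}

\begin{proof}
Gaussian integration by parts gives
\[
\E\,\mu(\omega(\pi))=\lambda^2\sum_t\E\,\mu^{\otimes2}\big(R(0)-R(\pi_t-\pi_t')\big).
\]
The left side is at most $\E\max_\pi\omega(\pi)\le C_S\lambda T$, as there are at most $3^{dT}$ paths. Also $\sup_{x\ne0}R(x)<R(0)$, because $R(x)<R(0)$ for each $x\neq0$ and $R$ vanishes at infinity. If $\ell_t\le1$, then $\mu^{\otimes2}(\pi_t\ne\pi'_t)\ge1/4$. Hence $\sum_t\P(\ell_t\le1)\le C_ST/\lambda$.

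Now let $F_z=(\ell(z)-1)_+\wedge\alpha$, so that $F_z\le2\alpha\rho(z)$. The derivative $\partial_z\ell(z)$ is the difference between the means of $\psi_z(\pi)$ given that $\pi$ does and does not visit $z$. It is therefore at least $0.9$, and
\[
0.9\sum_z\P(1<\ell(z)<1+\alpha)\le\sum_z\E\,\partial_zF_z=\frac1\lambda\sum_z\E[F_z\zeta(z)]\le\frac{2\alpha}\lambda\,\E\max_\pi|\zeta|(\pi).
\]
The last expectation is at most $\log\sum_\pi\E e^{|\zeta|(\pi)}\le C_ST$.
\end{proof}

If the gaps on both sides of a pin are large, then distant changes of the noise hardly affect it. The proof is the path exchange of Karlin and McGregor \cite{KM}.

\begin{lemma}\label{lem:switch}
Let $u\in[3,4]$, $1\le L\le w$ and $[t-w,t+w]\subset[2,T]$. Put $m=m^u_{64w}(t)$. If $m\ge10$ and $g_{[t-w,t]}\wedge g_{[t,t+w]}\ge5m$, then $m_L^{u+1/m}(t)\le m/4$.
\end{lemma}

\begin{proof}
Let $z$ be the pin at time $t$. Choose $f$ with $\|f\|_{64w}=m$ and $\ell(z;\omega+f)\le u$, and let $f^0=f\one_{[t-w,t+w]}$. By the Cauchy--Schwarz inequality, $\|f^0\|_L\le\sqrt{3w}\,|f|_2\le m/4$.

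Sample $\pi$ from $\mu^{\omega+f^0}$ and, independently, $\pi'$ from $\mu^{\omega+f}$. Their joint law is at most $e^{4m}\mu^{\otimes2}$. So, except with probability $2e^{-m}$, they meet both in $[t-w,t]$ and in $[t,t+w]$. On that event, exchange the two paths between their first and last meeting times in $[t-w,t+w]$. This is an involution that swaps $\pi_t$ and $\pi'_t$. It preserves probabilities, since the two environments agree on the interval. Hence the probabilities of visiting $z$ in the two environments differ by at most $2e^{-m}$.

The function $x\mapsto(1+e^{-x})^{-1}$ has derivative at least $1/200$ on $[3,5]$, and $400e^{-m}\le1/m$. It follows that $\ell(z;\omega+f^0)\le u+1/m$.
\end{proof}

The plan is as follows. By Lemma \ref{lem:pins}, the radius $m_L$ is typically at least of order $\lambda$. If (b) fails, it grows by a factor of at most $T^\theta$ as $L$ runs through about $\log T$ dyadic scales, so it is nearly constant on long stretches of scales. On such a stretch, Lemma \ref{lem:switch} shows that $m_L$ is at least of the order of the gap $g$ of a much longer interval. By Lemma \ref{lem:cost}, one can then raise the noise along the pins of a block by a total amount $g$, at bounded cost. By orthogonality across scales, raising it on one interval and lowering it on an earlier one typically costs almost nothing.

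Now consider an observer who sees the noise only after the lowered interval. For this observer, the deformation makes the actual position of the polymer more likely by a constant factor. But there are only polynomially many positions, and this keeps such conditional probabilities, suitably normalised, in a bounded range at most scales. A bounded quantity cannot have positive mean derivative along a deformation that nearly preserves the measure.

\subsection{Proof of (b)}

Fix $\theta\in(0,1/10]$ and an integer $n\ge2$, both to be chosen at the end. We write $o(1)$ for a quantity that tends to zero as $\lambda\wedge T\to\infty$, for fixed $d,S,\theta,n$, uniformly in $p$ and $h_0$. We always assume that $\lambda\wedge T$ is large. Put $M_-=\lambda/\log(\lambda\wedge T)$, so that
\[
M_-\to\infty,\qquad M_-/\lambda\to0,\qquad\log(M/M_-)\le(\theta+o(1))\log T .
\]

Choose the following independent parameters, independently of the noise. From now on, $\P$ and $\E$ include them.
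\begin{itemize}
\item The threshold $u$ is uniform in $[3,4]$. We abbreviate $m_L=m^u_L$.
\item The integer $j$ is uniform in $[\frac14\log_2T,\frac12\log_2T]$. We set $L=2^j$ and $w=2^{n+1}L$.
\item The integer $r$ is uniform in $[T/4,3T/4]$. We set $J=[r,r+2^nL)$ and $g=g_J$.
\item The integer $i$ is uniform in $[0,n-2]$. We set $N=2^iL$.
\end{itemize}
Note that $j$ takes at least $\frac13\log T$ values. Next, cut $J$ into consecutive intervals of length $4N$, and choose one of them, $B=[\tau-N,\tau+3N)$, uniformly. Define
\[
A^-=[\tau-N,\tau),\qquad s=\tau+N,\qquad \tau'=\tau+2N,\qquad A^+=[s,\tau'),\qquad s'=\tau+4N .
\]
Thus $A^-$ and $A^+$ are the first and third quarters of $B$.

Given $(u,j,i)$, each of the times $r-w$, $\tau$, $s$, $s'$ is obtained from $r$ by an independent shift of size $O(2^n\sqrt T)$. The same is true of a uniform element of $A^+$. The law of each is therefore within $O(2^n/\sqrt T)$ of that of $r$ in total variation. So, for a function of $(\omega,u,j,i)$ and of one such time, with oscillation $O(\log T)$, replacing the time by $r$ changes the expectation by $o(1)$. We call this \emph{shifting}.

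Our aim is a lower bound on
\[
\eps=\P\big(m^3_T(r)\ge M/20\big).
\]
Call a time $t$ \emph{good} if
\[
g_{[t-w,t+w]}<20\,m_L(t)<M .
\]
Let $G$ be the event that $s$, $s'$ and at least half of the times in $A^+$ are good. For each of these times, $[t-w,t+w]$ contains $J$. If such a time $t$ is good, it therefore carries a pin, and $g<20m_L(t)<M$.

\begin{lemma}\label{lem:plateau}
One has $\P(G^c)\le4\eps+Cn\theta+o(1)$.
\end{lemma}

\begin{proof}
By shifting and Markov's inequality, it suffices to show that $r$ is good except with probability $\eps+Cn\theta+o(1)$.

Let $\phi(x)=\log((x\vee M_-)\wedge M)$. The radii and the gaps are monotone in the scale, so the following averages over $j$ telescope:
\begin{align*}
\E\big[\phi(m_{64w}(r))-\phi(m_L(r))\big]&\le3(n+7)\theta+o(1),\\
\E\big[\phi(g_{[r,r+2w]})-\phi(g_{[r,r+w]})\big]&\le3\theta+o(1).
\end{align*}
Write $g^-=g_{[r-w,r]}$, $g^+=g_{[r,r+w]}$ and $g^\ast=g_{[r-w,r+w]}$. By shifting, both of the nonnegative variables $\phi(g^\ast)-\phi(g^\pm)$ have mean at most $3\theta+o(1)$.

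We now use Markov's inequality, Lemma \ref{lem:pins}, \eqref{eq:floor} and $m_{64w}\le m^3_T$. Outside an event of probability $\eps+Cn\theta+o(1)$, they give
\begin{equation}\label{eq:plateau}
M_-\le m_L(r)\le m_{64w}(r)\le2m_L(r)<M/10,\qquad g^\pm\ge M_-,\qquad\phi(g^\ast)\le\phi(g^\pm)+\log2 .
\end{equation}
Assume \eqref{eq:plateau}. If $g^-\wedge g^+<10m_L(r)$, then $\phi(g^\ast)<\log(20m_L(r))<\log M$, and so $r$ is good.

Otherwise, Lemma \ref{lem:switch} applies at $t=r$. It shows that the nonincreasing function $\sigma(u)=m^u_L(r)$ satisfies
\begin{equation}\label{eq:drop}
\sigma(u)\ge M_-,\qquad\sigma\big(u+1/\sigma(u)\big)\le\sigma(u)/2 .
\end{equation}
Two values of $u$ that satisfy \eqref{eq:drop} and have $\sigma(u)\in[2^l,2^{l+1})$ are less than $2^{-l}$ apart. Summing over $l$, the set of $u\in[3,4]$ satisfying \eqref{eq:drop} has measure at most $4/M_-=o(1)$.
\end{proof}

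Next we bring in the dimension. Let $q_t(z)$ be the conditional expectation of $\rho(z)$ given the noise at times $\ge t$. Let $\cF$ be generated by the parameters and by the noise at times $\ge\tau$.

A \emph{label} is a pair $\bz=(z,z')$ of sites, at times $s$ and $s'$ respectively. We put $Q(\bz)=q_{\tau'}(z')>0$. Given $K$, we call $\bz$ \emph{regular} if
\[
\mu(z'|z)>1/2,\qquad q_\tau(z)\ge Q(\bz)/K,\qquad q_\tau(z')\le KQ(\bz).
\]
Regularity is $\cF$-measurable. Each $z$ belongs to at most one regular label, so
\begin{equation}\label{eq:sum}
\sum_{\bz\text{ regular}}q_\tau(z)\le1 .
\end{equation}
The following lemma telescopes an entropy under polynomial volume growth, as is done in \cite{BDKY} for a different purpose.

\begin{lemma}\label{lem:entropy}
There is $K\ge24$ with $\log K\le Cd$ such that, with probability at least $7/8-o(1)$, the times $s$ and $s'$ carry pins and these form a regular label.
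\end{lemma}

\begin{proof}
By Lemma \ref{lem:pins}, pins $z$ and $z'$ at times $s$ and $s'$ exist with probability $1-o(1)$. By \eqref{eq:markov} they satisfy $\mu(z'|z)\ge0.9$. It suffices to show that
\begin{equation}\label{eq:two}
\P\Big(\Big|\log\frac{q_\tau(z')}{q_{\tau'}(z')}\Big|>\frac{\log K}2\Big)+\P\Big(\log\frac{q_\tau(z')}{q_\tau(z)}>\frac{\log K}2\Big)\le\frac{Cd}{\log K}+o(1),
\end{equation}
where both events include the existence of the pins.

For the first term, let $H(t,l)$ be the mean Shannon entropy of the probability vector $q_{t-l}(t,\cdot)$, for deterministic $t$ and $l$. It lies in $[0,d\log(2T+1)]$. Put $X_x=\log(q_\tau(s',x)/q_{\tau'}(s',x))$. Since $s'-\tau'=2N$ and $s'-\tau=4N$,
\[
\E\sum_x\rho(s',x)X_x=\E\big[H(s',2N)-H(s',4N)\big]\le3d+o(1).
\]
Here we shifted $s'$ to $r$ and then telescoped in $j$. Also $\E\sum_x\rho(s',x)e^{-X_x}=1$. As $|X|\le X+2e^{-X}$, we obtain $\E\sum_x\rho(s',x)|X_x|\le5d+o(1)$. Since $\rho(z')>1/2$, Markov's inequality bounds the first term in \eqref{eq:two}.

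For the second term, shift $\tau$ to $r$, so that $s=r+N$ and $s'=r+4N$. There are at most $(2T+1)^{d+1}$ sites, and $\E[\rho(\bar z)\one_{q_r(\bar z)<\alpha}]\le\alpha$ for each site $\bar z$. So, with probability $1-o(1)$, every pin $\bar z$ has $q_r(\bar z)\ge(2T+1)^{-d-2}$. Assume this, and fix $\omega$, $r$, $i$ and the parity of $j$.

As $j$ varies, the intervals $[r+N,r+4N]$ follow one another, sharing only endpoints. List the pins at these endpoints in order of time. Taking conditional expectations in \eqref{eq:markov} shows that $q_r(\bar z')\ge0.9\,q_r(\bar z)$ for consecutive pins $\bar z,\bar z'$ in the list. Thus $\log q_r$ decreases by less than $1$ at each of at most $C\log T$ steps, and it stays in an interval of length $Cd\log T$. The sum of its increases is therefore at most $Cd\log T$. So it increases by more than $\frac12\log K$ for at most a fraction $Cd/\log K$ of the values of $j$.
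\end{proof}

Fix this $K$. We now define the deformation. For $z\in J$ put
\[
b(z)=20m_L(z)\wedge g\wedge M,\qquad a^\pm=N^{-1}b\one_{A^\pm},\qquad a=a^+-a^- .
\]
At a good time, $b$ takes the value $g$ at the pin. Each of the directions $\sum_za^\pm(z)\psi_z$ has $\|\cdot\|_L$-norm at most $g$.

\begin{lemma}\label{lem:haar}
One has $\E|\delta a|+\E[|\partial_ag|/g]\le C/\sqrt n$.
\end{lemma}

\begin{proof}
Cut $J$ into $2^n$ blocks $I$ of length $L$, and let $a_I=L^{-1}b\one_I$. These fields do not depend on $i$ or $B$. The field $a^\pm$ is the average of $a_I$ over $I\subset A^\pm$. Since $L\ge T^{1/4}$ and $\theta\le1/10$, Lemma \ref{lem:cost} with $\Lambda=20$ gives $\E(\delta a_I)^2\le401$, for all values of the parameters. Moreover, $|\partial_{a_I}g|\le4g$.

It remains to show that, for any real numbers $x_I$,
\[
\E_{i,B}\,(x_{A^+}-x_{A^-})^2\le\frac{16}{n-1}\,2^{-n}\sum_Ix_I^2 ,
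\]
where $x_A$ is the average over $I\subset A$, and $\E_{i,B}$ averages over $i$ and $B$. Let $x^{(i)}$ be the function on $J$ obtained by averaging over consecutive intervals of length $2^iL$. Let $\|\cdot\|$ be the normalised $\ell^2$ norm on $J$. For fixed $i$, the mean of $(x_{A^+}-x_{A^-})^2$ over $B$ is at most
\[
8\|x^{(i)}-x^{(i+2)}\|^2=8\big(\|x^{(i)}\|^2-\|x^{(i+2)}\|^2\big).
\]
The sum over $i$ telescopes.
\end{proof}

Finally we build the test function. For a label $\bz=(z,z')$ set
\[
v(\bz)=g\wedge20m_L(z)\wedge20m_L(z'),\qquad y(\bz)=\big(2v(\bz)/g-1\big)_+\in[0,1].
\]
The function $v(\bz)$ is $20$-Lipschitz for $\|\cdot\|_L$, and it vanishes unless $\bz$ is the label formed by the pins. On $G$, that label has $v=g$ and $y=1$, and both identities persist in a neighbourhood of $\omega$.

Let $\tilde\omega$ agree with $\omega$ at times $\ge\tau$, and be an independent copy of it at earlier times. Given $\cF$, the environments $\omega$ and $\tilde\omega$ are independent and have the same law. A tilde marks quantities computed from $\tilde\omega$, and $\tilde\E,\tilde\P$ integrate out the resampled noise. Define
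\[
\Psi(\bz)=\tilde\E\,\frac{\tilde v(\bz)}{\tilde v(\bz)+g},\qquad\Theta=\sum_\bz y(\bz)\,F\Big(\frac{\Psi(\bz)}{Q(\bz)}\Big),
\]
where $F$ is the logarithm truncated to $[-2\log K,2\log K]$. Then $\Theta$ is locally Lipschitz in $\omega$, and $|\Theta|\le2\log K$.

We need two bounds on $\Psi$. Since $\tilde v(\bz)>0$ forces $z$ and $z'$ to be pins of $\tilde\omega$,
\begin{equation}\label{eq:Psi-up}
\Psi(\bz)\le\tilde\P(\tilde v(\bz)>0)\le2\big(q_\tau(z)\wedge q_\tau(z')\big).
\end{equation}
On the other hand, if $y(\bz)>0$ then $v(\bz)>g/2$, and so $\Psi(\bz)\ge\frac13\tilde\P(\tilde v(\bz)\ge v(\bz))$. Given $\cF$, the last probability is the survival function of $v(\bz)$ evaluated at $v(\bz)$ itself. It is thus stochastically at least a uniform variable. Hence
\begin{equation}\label{eq:Psi-down}
\P\big(y(\bz)>0,\ \Psi(\bz)\le x\,\big|\,\cF\big)\le3x
\end{equation}
for every $\cF$-measurable $x>0$.

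\begin{lemma}\label{lem:response}
The variable $\partial_a\Theta$ is integrable. If $\P(G^c)\le1/8$, then
\[
\E\,\partial_a\Theta\ge\frac1{256}-C\,\P(G^c)\log K-\E\frac{|\partial_ag|}g .
\]
\end{lemma}

\begin{proof}
Let $W(\bz)$ be the event that $y(\bz)>0$ and $K^{-2}Q(\bz)<\Psi(\bz)<K^2Q(\bz)$. Split this range of $\Psi$ into dyadic intervals and use \eqref{eq:Psi-down} on each. This gives
\begin{equation}\label{eq:window}
\E\big[\one_{W(\bz)}/\Psi(\bz)\,\big|\,\cF\big]\le C\log K .
\end{equation}
The function $Q(\bz)$ depends only on the noise at times $\ge\tau'$, so $\partial_aQ(\bz)=0$. Suppressing the label, we get almost surely
\begin{equation}\label{eq:dTheta}
\partial_a\Theta=\sum_\bz(\partial_ay)\,F(\Psi/Q)+\sum_\bz y\,\one_W\frac{\partial_a\Psi}\Psi .
\end{equation}
We have $|\partial_av|\le40g$ and $|\partial_ag|\le8g$, so $|\partial_ay|\le C$. Almost surely $\partial_ay$ vanishes for all but one label, and on $G$ it vanishes for all of them. The first sum in \eqref{eq:dTheta} is therefore bounded by $C\one_{G^c}\log K$ in absolute value.

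\emph{The derivative of $\Psi$.} Deforming $\omega$ on $A^-$ leaves $\tilde\omega$ unchanged, while deforming it on $A^+$ changes $\tilde\omega$ in the same way. Let $\dot v$ be the derivative of $v(\bz)$ at $\tilde\omega$ in the direction $\sum_{\bar z}a^+(\bar z)\psi_{\bar z}$, where $a^+$ is computed from $\omega$. Then
\begin{equation}\label{eq:dPsi}
\Big|\partial_a\Psi-\tilde\E\frac{g\,\dot v}{(\tilde v+g)^2}\Big|\le\Psi\,\frac{|\partial_ag|}g .
\end{equation}
Also, $|\dot v|\le20g\,\one_{\tilde v>0}$ almost surely. Together with \eqref{eq:window}, this shows that $\partial_a\Theta$ is integrable.

Suppose now that $y(\bz)>0$, that $\tilde v(\bz)>0$, and that $\tilde G$ holds. Then $z$ is a pin for both environments, and $v(\bz)$ coincides with the gap in a neighbourhood of $\tilde\omega$. Every site $\bar z$ with $a^+(\bar z)>0$ is a pin of $\omega$, and is not earlier than $z$. The transition probability $\mu(\bar z|z)$ is the same in both environments. So \eqref{eq:markov} gives $\tilde\rho(\bar z)\ge0.95\cdot0.9>0.85$. By \eqref{eq:response},
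\[
\dot v\ge\frac1{2N}\sum_{\bar z\in A^+}b(\bar z)\ge\frac g4\,\one_G .
\]
We conclude that, whenever $y(\bz)>0$,
\begin{equation}\label{eq:pointwise}
\frac{g\,\dot v}{(\tilde v+g)^2}\ge\frac1{16}\one_G\one_{\tilde G}\one_{\tilde v>0}\one_{\tilde g\le g}-20\,\one_{\tilde G^c}\one_{\tilde v>0}.
\end{equation}
Insert \eqref{eq:dPsi} and \eqref{eq:pointwise} into the second sum of \eqref{eq:dTheta}. Since $\sum_\bz y\le1$, the error in \eqref{eq:dPsi} contributes at most $|\partial_ag|/g$.

\emph{The negative term of \eqref{eq:pointwise}.} The probability $\tilde\P(\tilde G^c,\tilde v>0)=\P(G^c,v>0\,|\,\cF)$ is $\cF$-measurable. By \eqref{eq:window}, the mean contribution of this term is in absolute value at most
\[
C\log K\ \E\sum_\bz\P\big(G^c,v(\bz)>0\,\big|\,\cF\big)\le C\,\P(G^c)\log K .
\]

\emph{The positive term of \eqref{eq:pointwise}.} Put $P(\bz)=\P(G\cap W(\bz)\,|\,\cF)$, and recall that $y=1$ on $G\cap W$. Since $\omega$ and $\tilde\omega$ are conditionally independent and have the same law,
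\[
\E\big[\one_{G\cap W}\,\tilde\P(\tilde G,\tilde v>0,\tilde g\le g)\,\big|\,\cF\big]\ge\P\big(G\cap W,\ \tilde G\cap\tilde W,\ \tilde g\le g\,\big|\,\cF\big)\ge\tfrac12P(\bz)^2 .
\]
Keep only the regular labels, and use \eqref{eq:Psi-up}, \eqref{eq:sum} and the Cauchy--Schwarz inequality. The mean contribution of this term is at least
\[
\frac1{64}\,\E\sum_{\bz\text{ regular}}\frac{P(\bz)^2}{q_\tau(z)}\ \ge\ \frac1{64}\Big(\E\sum_{\bz\text{ regular}}P(\bz)\Big)^2 .
\]
For a regular label, \eqref{eq:Psi-up} gives $\Psi\le2KQ<K^2Q$, and \eqref{eq:Psi-down} gives
\[
\P(y>0,\ \Psi\le K^{-2}Q\,|\,\cF)\le3q_\tau(z)/K .
\]
By Lemma \ref{lem:entropy} and \eqref{eq:sum}, it follows that
\[
\E\sum_{\bz\text{ regular}}P(\bz)\ge\frac78-o(1)-\P(G^c)-\frac3K\ge\frac12 .
\]
So the positive term contributes at least $1/256$.
\end{proof}

We can now conclude. Apply \eqref{eq:ibp} for each value of the parameters, and average. By Lemma \ref{lem:haar},
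\[
\E\,\partial_a\Theta=\E[\Theta\,\delta a]\le C\log K/\sqrt n .
\]
Compare this with Lemma \ref{lem:response}, and recall that $\log K\le Cd$. We obtain
\[
1\le Cd\big(\P(G^c)+n^{-1/2}\big),
\]
an inequality that holds trivially if $\P(G^c)>1/8$. By Lemma \ref{lem:plateau}, there is thus an absolute constant $C_0\ge1$ such that
\[
1\le C_0d\big(\eps+n\theta+n^{-1/2}\big)+o(1).
\]
Take $n=\lceil16C_0^2d^2\rceil$, and $\theta=c/d^3$ with $c$ so small that $C_0dn\theta\le1/4$. Then $\eps\ge1/(4C_0d)$ once $\lambda\wedge T$ is large enough. By the definitions of $\eps$ and $r$,
\[
\bar m\ge\frac{\eps M}{50}\ge\frac{M}{200\,C_0d}.
\]
Choosing $c\le1/(200C_0)$ from the start proves (b).\qed

\begin{remark}
The dimension affects the exponent only through Lemma \ref{lem:entropy}, where polynomial volume growth allows an entropy of order $d$ per dyadic scale. This is the step that fails on a tree. We do not expect $d^{-3}$ to be sharp, as \cite{CGMMP} predicts a decay of order $1/d$. Two restrictions remain. First, $\lambda_0$ is not claimed to be the critical coupling, since the proof needs a pin at most times. Second, Lemma \ref{lem:switch} and \eqref{eq:markov} use the fact that lattice paths can meet exactly, so regularisation by a mollifier in the continuum is not covered.
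\end{remark}

\end{document}
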